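\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{A Kac Model for Bosons: Condensation in Finite Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an isolated stochastic system of $N$ colliding bosons, described by the occupation numbers of the energy levels, in a box or in a trap. Below the critical energy, the ground state becomes macroscopically occupied, with the fraction predicted by Einstein, within a kinetic time that does not depend on $N$. As $N\to\infty$ the system is governed by the isotropic bosonic Uehling--Uhlenbeck equation. Along subsequences this holds for all times, through blow-up, and the Dirac mass of the solution is the limit of the occupation of a single quantum state.
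\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kinetic theory replaces a large system of colliding particles by a closed equation for the one-particle distribution. For classical hard spheres this was justified by Lanford \cite{La} for short times, and by Deng, Hani and Ma \cite{DHM} for as long as the solution stays regular. For weakly interacting quantum particles the corresponding equation is that of Nordheim \cite{No} and Uehling and Uhlenbeck \cite{UU} (U-U equation below); see \cite{BCEP,ESY}. For a homogeneous gas of bosons it is
\begin{equation}\label{UU3}
\partial_tf=\int dv_*\int d\omega\,B\,\big[f'f_*'(1+f)(1+f_*)-ff_*(1+f')(1+f_*')\big].
\end{equation}

Kac \cite{Kac} proposed to study the passage to the kinetic description on a random collision process. He asked for propagation of chaos, and for relaxation to equilibrium in a time independent of $N$. For classical particles both were obtained in \cite{MM}. Colangeli, Pezzotti and Pulvirenti \cite{CPP} added Pauli exclusion to the process and derived the fermionic U-U equation; see also \cite{CW}. They left the case of bosons open, pointing to the concentration of particles as the obstacle.

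Concentration does occur, and its theory is developed for functions of the energy $x$ alone. For a contact interaction, after a change of units, the equation is then
\begin{equation}\label{UU}
x^\sigma\partial_tf(x)=\iint_{x_*>0} dy\,dz\,\min\{x,x_*,y,z\}^\sigma\big[f_yf_z(1+f_x)(1+f_{x_*})-f_xf_{x_*}(1+f_y)(1+f_z)\big],
\end{equation}
where $x_*=y+z-x$, $f_y=f(y)$, and $x^\sigma$ is the density of states. The isotropic form of \eqref{UU3} for hard spheres has $\sigma=1/2$. The case $\sigma=2$ is the ergodic quantum Boltzmann equation of a three-dimensional harmonic trap \cite{LRW,HWC}, on which models of condensate growth in experiments are based.

For $\sigma=1/2$, Lu \cite{Lu04} constructed global measure solutions. Escobedo and Vel\'azquez \cite{EV1,EV2} proved that bounded solutions blow up below the critical temperature, and they and Lu \cite{Lu13,Lu14} showed that a Dirac mass forms at $x=0$. Solutions converging strongly to equilibrium were obtained by Cai and Lu \cite{CL} and, for more degenerate kernels, by Luo and Liu \cite{LL}. For anisotropic solutions, which are known to exist for short times or small data, see \cite{BE,LiLu}.

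These theorems do not show that a system of $N$ bosons condenses. The factorization behind \eqref{UU} is doubtful once a few states carry a positive fraction of the particles. Moreover, one has to decide how to continue the equation past blow-up (see \cite{EMV,Sp}). Finally, a Dirac mass in the limit could be spread over many low levels, none of them macroscopically occupied.

Here we settle these points for a Kac model with Bose enhancement. It is the quantum Boltzmann master equation of Gardiner and Zoller \cite{GZ}, in the ergodic form simulated in \cite{JGZ}, with the kernel of \eqref{UU}. For every $\sigma>0$ we prove that the occupation numbers, including that of the ground state, relax to the Bose--Einstein values in a time independent of $N$. We also show that every limit of the process solves \eqref{UU} for all times, with a condensate that takes part in the collisions. To our knowledge neither a kinetic limit nor condensation was known for such a system. For $\sigma>1$ the kernel in Lu's weak formulation is unbounded, and the existence of condensing solutions also seems to be new.

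Two related particle results should be mentioned. Merino-Aceituno \cite{Me} proved a mean-field limit for isotropic four-wave equations with simplified kernels. Chen and Mezher \cite{CM} obtained condensation, in an iterated limit and from a nonzero initial ground state amplitude, for bosons that lose energy to a radiation field. Our system conserves its energy, and its ground state may be empty initially.

The main difficulty is the noise. The jump rates are quartic in the occupation numbers, and the quartic terms cancel in the drift but add in the variance. On the lowest levels the noise can therefore be as strong as the drift, for arbitrarily large $N$. We handle it by an exact inequality for the logarithm of a weighted count of particles and states (Proposition \ref{lyap}). It uses the convexity property of the cubic term found in \cite{Lu13,EV1}. For the kinetic equation, a logarithmic estimate with the same choice of scales is due to Luo and Liu \cite{LL}; what we add is that such an estimate holds for the jump process down to the level spacing. Relaxation then follows from an entropy production argument in the spirit of \cite{GPV}.

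The results have limits. The model records energies and not directions, and we give no rate of relaxation. Convergence of the whole sequence is proved for $\sigma\le1$ while the solution is regular. Otherwise we have no uniqueness theorem for \eqref{UU}, and the kinetic limit is taken along subsequences. The condensation theorem needs no subsequences.

\section{The model and the scaling limit}

A particle has energy $x_j=jh$, $j=0,1,2,\dots$, and level $j$ contains $g_j$ quantum states. We assume that the integers $g_j$ satisfy
\begin{equation}\label{g}
1=g_0\le g_1\le g_2\le\dots,\qquad g_j/j^\sigma\to A\in(0,\infty),
\end{equation}
for some $\sigma>0$. The choice $g_j=1+\lfloor\sqrt j\rfloor$ is the smoothed spectrum of a box, and $g_j=(j+1)(j+2)/2$ is the spectrum of the harmonic trap. The state space is the finite set
\[
\Omega_h=\Big\{n=(n_j)_{j\ge0}:\ n_j\in\{0,1,2,\dots\},\ \sum_jn_j=N,\ \sum_jjn_j=K\Big\}.
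\]
Define
\[
f_j=\frac{n_j}{g_j},\qquad f_{ij}=\frac{n_i(n_j-\delta_{ij})}{g_i(g_j+\delta_{ij})},\qquad
P_{ij}=\frac{(g_i+n_i)(g_j+n_j+\delta_{ij})}{g_i(g_j+\delta_{ij})}=1+f_i+f_j+f_{ij}.
\]
For $i\ne j$ we have $f_{ij}=f_if_j$, and $P_{ij}=(1+f_i)(1+f_j)$ is the usual Bose factor. Also $f_{ii}\le f_i^2$.

A collision is labelled by $q=(a,b,c)$ with $b,c>a\ge0$, and we always write $d=b+c-a$. Thus $a$ is the lowest and $d$ the highest of the four levels. Let $v_q=e_a+e_d-e_b-e_c$, where $e_j$ are the unit vectors. The process $n(t)$ jumps from $n$ to $n\pm v_q$ at the rates
\begin{equation}\label{rates}
r_q^+=h^2g_a\,f_{bc}\,P_{ad},\qquad r_q^-=h^2g_a\,f_{ad}\,P_{bc}.
\end{equation}
We denote its generator by $L$ and its law at time $t$ by $\nu_t$. Let
\[
w(n)=\prod_j\binom{n_j+g_j-1}{n_j}\ge1,\qquad Z=\sum_{n\in\Omega_h}w(n),\qquad \pi=w/Z .
\]
Since $w(n+e_j)/w(n)=(g_j+n_j)/(n_j+1)$, we have $w(n)r_q^+(n)=w(n+v_q)r_q^-(n+v_q)$. So the microcanonical measure $\pi$ of the ideal Bose gas is reversible. We shall not need irreducibility.

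We give each particle the mass $m=h^{\sigma+1}/A$ and consider the limit
\begin{equation}\label{scaling}
h\to0,\qquad mN\to\rho>0,\qquad mhK\to E>0 .
\end{equation}
With the factor $h^2$ in \eqref{rates}, a thermal particle undergoes of order one collisions per unit time. The empirical measure is
\[
\mu=\sum_j\mu_j\delta_{x_j},\qquad \mu_j=mn_j=h\gamma_jf_j,\qquad \gamma_j:=mg_j/h .
\]
Throughout, $h$ is small, and $C,\kappa$ are positive constants independent of $h$, of time and of the configuration. By \eqref{g}, $\kappa(x_j+h)^\sigma\le\gamma_j\le C(x_j+h)^\sigma$, and $\gamma_j-x_j^\sigma\to0$ uniformly for bounded $x_j$.

\begin{rem}\label{quantum}
The process gives the exact occupation statistics of a unitary $N$-boson dynamics with a random pair interaction. For each $q$, and each choice of states $p_1,p_2,p_3,p_4$ in the levels $a,d,b,c$, set
\[
V=h\,[g_bg_d(g_c+\delta_{bc})]^{-1/2}\,\mathbf a^*_{p_1}\mathbf a^*_{p_2}\mathbf a_{p_3}\mathbf a_{p_4}.
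\]
Consider $i\,d\psi=H_0\psi\,dt+\sum_V(V\psi\circ dB_V+V^*\psi\circ d\bar B_V)$, where $H_0=\sum_jx_jn_j$ and the $B_V$ are independent standard complex Brownian motions. This evolution conserves $N$ and $H_0$. Averaged observables evolve with the generator
\[
G\mapsto\sum_V\Big(V^*GV+VGV^*-\tfrac12\{V^*V+VV^*,G\}\Big).
\]
For fixed $q$ the commutation relations give $\sum V^*V=r_q^+$ and $\sum VV^*=r_q^-$. On functions of $n$ this generator is therefore $L$.
\end{rem}

\section{The empirical measure and its asymptotics}

Let $\vp_j=\vp(x_j)$ and $\Delta_q\vp=\vp_a+\vp_d-\vp_b-\vp_c$. The quartic terms cancel in $r_q^+-r_q^-$, so that
\begin{align}
L\la\vp,\mu\ra&=h^3\sum_q\gamma_a\,\Delta_q\vp\,\big[f_{bc}(1+f_a+f_d)-f_af_d(1+f_b+f_c)\big]\label{drift1}\\
&=h^3\sum_{i+j=k+l}\gamma_{\min\{i,j,k,l\}}\,f_{ij}\,(\tfrac12+f_k)\,(\vp_k+\vp_l-\vp_i-\vp_j).\label{drift2}
\end{align}
The formal limit of \eqref{drift2} is
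\begin{equation}\label{Q}
Q(\vp,F)=\iint\mathcal J_\vp(y,z)\,F(dy)F(dz)+\iiint\mathcal K_\vp(x,y,z)\,F(dx)F(dy)F(dz),
\end{equation}
where
\[
\mathcal K_\vp=W\Delta\vp,\qquad \Delta\vp=\vp(x)+\vp(x_*)-\vp(y)-\vp(z),\qquad
\mathcal J_\vp(y,z)=\frac12\int_0^{y+z}\mathcal K_\vp\,x^\sigma dx .
\]
Here $W=\min\{x,x_*,y,z\}^\sigma/(xyz)^\sigma$ when the four energies are positive. If $x_*>0$ and exactly one of $x,y,z$ vanishes, $W$ is the product of the other two raised to the power $-\sigma$. In all other cases $W=0$ and $\mathcal K_\vp=0$.

Let $\mathcal M$ be the set of positive measures on $[0,\infty)$ with mass at most $\rho+1$ and energy at most $E+1$. It is compact for weak convergence, which we metrize by the bounded Lipschitz distance $\mathrm d$. We write
\[
M_p(F)=\int x^p\,dF,\qquad \Lambda(F)=\int_{(0,\infty)}x^{1-\sigma}dF,\qquad \Lambda_\ep(F)=\int_{(0,\ep)}x^{1-\sigma}dF,
\]
with $0^p=\infty$ for $p<0$. These functionals are lower semicontinuous. Note that
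\begin{equation}\label{Lam}
h\sum_jx_jf_j\le C\Lambda(\mu),\qquad \Lambda\le\Lambda_{1/2}+C\quad\text{on }\mathcal M .
\end{equation}

\begin{definition}\label{weak}
A \emph{weak solution} of \eqref{UU} is a continuous path $F_t\in\mathcal M$ with mass $\rho$ and energy $E$, such that $\Lambda(F_t)\in L^2_{loc}(dt)$ and
\[
\la\vp,F_t\ra=\la\vp,F_0\ra+\int_0^tQ(\vp,F_s)\,ds\qquad\text{for all }\vp\in C_b^2([0,\infty)).
\]
It is \emph{regular} if $M_{-\sigma}(F_t)$ is locally bounded and $M_2(F_t)$ is locally integrable in $t$.
\end{definition}

For $\sigma\le1$ the functional $\Lambda$ is bounded on $\mathcal M$, and for $\sigma=1/2$ weak solutions are the conservative measure solutions of \cite{Lu04,CL}. If $F=x^\sigma f\,dx$, then $M_{-\sigma}(F)=\int f\,dx$, which is finite when $f$ is bounded.

For $0<\ep\le1/2$, let $\chi_\ep\in C_c((0,\infty))$ take values in $[0,1]$ and equal $1$ on $[\ep,1/\ep]$. Write $\xi_1\le\xi_2\le\xi_3$ for $x,y,z$ in increasing order. Define $Q_\ep$ by inserting in \eqref{Q} the factor $\chi_\ep(\max\{y,z\})$ in the first integral and $\chi_\ep(\xi_2)\chi_\ep(\xi_3)$ in the second.

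\begin{lem}\label{consist}
Fix $\vp\in C_b^2$ and set $\mathcal R_\ep=(1+\Lambda)\Lambda_\ep+\ep\Lambda^2+\ep^\sigma$. Then $Q_\ep(\vp,\cdot)$ is continuous on $\mathcal M$, and
\begin{equation}\label{rem}
|Q(\vp,F)-Q_\ep(\vp,F)|\le C\mathcal R_\ep(F),\qquad |L\la\vp,\mu\ra-Q_\ep(\vp,\mu)|\le C\mathcal R_\ep(\mu)+o(1).
\end{equation}
Here $C$ does not depend on $\ep$, and $o(1)\to0$ uniformly on $\Omega_h$ for fixed $\ep$. Moreover
\begin{equation}\label{noise}
m^2\sum_q(r_q^++r_q^-)(\Delta_q\vp)^2\le Ch^{\min\{\sigma,2\}}(1+\Lambda(\mu)^2).
\end{equation}
\end{lem}

\begin{proof}
For $x_*\ge0$ we have $|\Delta\vp|\le C|x-y||x-z|\le C\xi_2\xi_3$ and $|\Delta\vp|\le C\min\{|x-y|,|x-z|\}\le C\xi_2$. Also $W\le(\xi_2\xi_3)^{-\sigma}$ and $x^\sigma W\le\max\{y,z\}^{-\sigma}$. Hence
\begin{equation}\label{KJ}
|\mathcal K_\vp|\le C(\xi_2\xi_3)^{1-\sigma}\min\{1,\xi_3^{-1}\},\qquad |\mathcal J_\vp|\le C\max\{y,z\}^{1-\sigma},
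\end{equation}
while $\mathcal K_\vp=0$ if $\xi_2=0$, and $\mathcal J_\vp(0,0)=0$. So the integrals in \eqref{Q} are absolutely bounded by $C\Lambda$ and $C\Lambda^2$. The cutoff changes the cubic integral only where $\xi_2<\ep$ or $\xi_3>1/\ep$, and these regions contribute at most $C\Lambda_\ep\Lambda$ and $C\ep\Lambda^2$. It changes the quadratic integral by at most $C(\Lambda_\ep+\ep^\sigma)$. The same bounds hold for the sums in \eqref{drift2}, because $\gamma_j$ is nondecreasing and comparable to $x_j^\sigma$ for $j\ge1$.

On $\{\xi_2>0\}$ we have $W=(\xi_2\xi_3)^{-\sigma}\min\{1,(x_*/\xi_1)_+^\sigma\}$. The last factor is bounded, and is discontinuous only at $\xi_1=x_*=0$, where $\Delta\vp=0$. So $\mathcal K_\vp$ is continuous on $\{\xi_2>0\}$. For the same reason, the kernel obtained on replacing $x_j^\sigma$ by $\gamma_j$ converges to it locally uniformly there. By dominated convergence, both statements hold for $\mathcal J_\vp$ and its Riemann sums away from $(0,0)$. It remains to replace $f_{ii}$ by $f_i^2$. We have
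\[
0\le h^2\gamma_i^2(f_i^2-f_{ii})\le\mu_i^2/g_i+m\mu_i,
\]
and on the support of the cutoffs $x_i$ is bounded below, so that $g_i\to\infty$. This proves \eqref{rem} and the continuity of $Q_\ep$.

The quadratic and cubic terms in \eqref{noise} contribute at most $Cm(\Lambda+\Lambda^2)$. The quartic term is
\[
2h^3\sum_q\gamma_af_af_{bc}|\Delta_q\vp|\cdot mf_d|\Delta_q\vp|,
\]
and $mf_d|\Delta_q\vp|\le C(h/x_d)^\sigma\min\{1,x_d^2\}\le Ch^{\min\{\sigma,2\}}$. The remaining sum is at most $C\Lambda^2$.
\end{proof}

\section{The main results}

We recall the equilibrium of the ideal Bose gas. There is a unique measure
\begin{equation}\label{BE}
\bar F=x^\sigma\bar f(x)\,dx+\rho_0\delta_0,\qquad \bar f(x)=\frac1{e^{\alpha+\beta x}-1},\qquad \alpha,\rho_0\ge0,\quad\beta>0,\quad\alpha\rho_0=0,
\end{equation}
with mass $\rho$ and energy $E$. Its condensate fraction is given by Einstein's formula
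\[
\frac{\rho_0}\rho=\Big(1-(E/E_c)^{\frac{\sigma+1}{\sigma+2}}\Big)_+,\qquad
E_c=\Gamma(\sigma+2)\zeta(\sigma+2)\Big(\frac{\rho}{\Gamma(\sigma+1)\zeta(\sigma+1)}\Big)^{\frac{\sigma+2}{\sigma+1}} .
\]
Set $\bar\mu_0=\rho_0$ and $\bar\mu_j=mg_j\bar f(x_j)$ for $j\ge1$. Then $\bar\mu=\sum_j\bar\mu_j\delta_{x_j}$ converges weakly to $\bar F$.

We consider initial laws $\nu_0$ on $\Omega_h$, under the following assumptions.
\begin{itemize}
\item[\textbf{1.}] Conditions \eqref{g} and \eqref{scaling} hold.
\item[\textbf{2.}] $\EE M_{1+\sigma}(\mu(0))$ is bounded as $h\to0$.
\end{itemize}
We write $H$ for relative entropy and $\|\cdot\|$ for the total variation norm.

\begin{teo}[Condensation and relaxation]\label{T1}
Under assumptions \textbf{1} and \textbf{2},
\begin{equation}\label{main}
\lim_{\substack{h\to0\\ t\to\infty}}\EE\sum_{j\ge0}|\mu_j(t)-\bar\mu_j|=0,\qquad
\lim_{\substack{h\to0\\ t\to\infty}}\frac1NH(\nu_t|\pi)=0,
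\end{equation}
with no relation imposed between $h$ and $t$. In particular, for every $\eta>0$ there are $T<\infty$ and $h_0>0$ such that
\[
\PP\Big(\Big|\frac{n_0(t)}N-\frac{\rho_0}\rho\Big|>\eta\Big)<\eta\qquad\text{for all }t\ge T,\ h\le h_0 .
\]
If $\sigma<1$, assumption \textbf{2} is not needed, and these statements hold uniformly over all initial configurations.
\end{teo}

\begin{teo}[Kinetic limit]\label{T2}
Assume \textbf{1} and \textbf{2}, and let $\mu(0)$ converge weakly in probability to a deterministic $F_0$. Then the processes $\mu(\cdot)$ are tight in $D([0,\infty),\mathcal M)$, and every limit in law $F$ has the following properties.
\begin{itemize}
\item[(a)] Almost surely, $F$ is a global weak solution with datum $F_0$, and $M_2(F_t)\in L^1_{loc}(dt)$.
\item[(b)] Jointly with $\mu\to F$, the function $t\mapsto mn_0(t)$ converges in law in $L^2_{loc}(dt)$ to $t\mapsto F_t(\{0\})$.
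\item[(c)] $\EE\|F_t-\bar F\|\to0$ as $t\to\infty$. So if $E<E_c$, almost surely $F_t(\{0\})>0$ at some finite time.
\item[(d)] Let $\sigma\le1$ and $M_{-\sigma}(F_0)<\infty$. There is a unique regular solution on a maximal interval $[0,T_*)$, $T_*>0$, and $F$ coincides with it there. Hence the whole family $\mu(t)$ converges to it in probability, locally uniformly on $[0,T_*)$. If $T_*=\infty$, then $\sup_{t\ge0}\EE\,\mathrm d(\mu(t),F_t)\to0$.
\end{itemize}
\end{teo}

Part (d) is propagation of chaos: the energies of any fixed number of randomly chosen particles become independent, with law $F_t/\rho$. It also gives $n_0(t)/N\to0$ for $t<T_*$. For such data with $E<E_c$, the condensation time is therefore of order exactly one.

\section{Low energy estimates}

\subsection{A logarithmic Lyapunov function}
For $0\le\theta<1$ and $a\ge0$ define, with $0^0=1$,
\[
\lambda_a=h^2\sum_{b,c>a}f_{bc}\,\theta^{|b-c|}\big(1-\theta^{\min\{b,c\}-a}\big)^2\ge0 .
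\]
We claim that
\begin{equation}\label{convex}
h^2\sum_{b,c>a}(1-\theta^{b-a})(1-\theta^{c-a})\big[f_{bc}(1+f_d)-f_dP_{bc}\big]\ge\lambda_a-C\Lambda(\mu),
\end{equation}
with $C$ independent of $\theta$ and $a$. Indeed, the bracket equals $f_{bc}-f_d(f_b+f_c)-f_d$. The last term costs at most $h^2\sum_dd\,f_d\le C\Lambda$. Since $c-a=d-b$, the middle term gives
\[
-2h^2\sum_{a<b<d}(1-\theta^{b-a})(1-\theta^{d-b})f_bf_d .
\]
Rename $d$ as $c$ and add the terms $f_{bc}$ with $b\ne c$. For $b<c$ the coefficient of $2h^2f_bf_c$ becomes
\[
(1-\theta^{b-a})(\theta^{c-b}-\theta^{c-a})=\theta^{c-b}(1-\theta^{b-a})^2 .
\]
The terms with $b=c$ complete $\lambda_a$, and \eqref{convex} follows.

Only collisions with $a=0$ change $n_0$. For these, $r_q^+-r_q^-\ge h^2n_0[f_{bc}(1+f_d)-f_dP_{bc}]$. So \eqref{convex} with $\theta=0$ gives
\begin{equation}\label{n0}
L\mu_0\ge-C\Lambda(\mu).
\end{equation}

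The next inequality includes all the noise. For this it is essential to count the states together with the particles.

\begin{prop}\label{lyap}
Let $0<\theta<1$ and $Y=\sum_j\theta^j(n_j+g_j)$. For every configuration,
\begin{equation}\label{Llog}
L\log Y\ge\log2\,\sum_a\frac{\theta^a(n_a+g_a)}Y\,\lambda_a-C\Lambda(\mu),
\end{equation}
with $C$ independent of $\theta$.
\end{prop}

\begin{proof}
Put $s_a=\theta^a/Y$. Since $g_a\ge1$, we have $s_a\le1/(n_a+g_a)\le1/(1+f_a)$. The jump $\pm v_q$ multiplies $Y$ by $1\pm\tau_qs_a$, where
\[
\tau_q=(1-\theta^{b-a})(1-\theta^{c-a})\in(0,1).
\]
For $f>0$ we have
\begin{equation}\label{elem}
(1+f)\log(1+s)+f\log(1-s)\ge0\qquad\text{for }0\le s\le\frac1{1+f}.
\end{equation}
In fact the left side is concave in $s$ and vanishes at $s=0$. At the other endpoint it is nonnegative, because $u\mapsto u\log(1+1/u)$ is increasing.

Set $U_a=(1+f_a)\log(1+s_a)$. Concavity of the logarithm and \eqref{elem} give
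\[
(1+f_a)\log(1+\tau_qs_a)\ge\tau_qU_a,\qquad f_a\log(1-\tau_qs_a)\ge-\tau_qU_a,
\]
the second inequality being trivial if $f_a=0$. Inserting the rates \eqref{rates},
\[
L\log Y\ge\sum_ag_aU_a\;h^2\sum_{b,c>a}\tau_q\big[f_{bc}(1+f_d)-f_dP_{bc}\big].
\]
Finally, $g_aU_a$ lies between $(\log2)(n_a+g_a)s_a$ and $(n_a+g_a)s_a$, and the latter numbers sum to one. So \eqref{Llog} follows from \eqref{convex}.
\end{proof}

\subsection{Occupation of the low excited levels}

\begin{prop}\label{low}
For every initial law, every $t\ge0$ and $0<\ep\le1/2$,
\begin{align}
\EE\int_t^{t+1}\mu(s)\big((0,\ep)\big)^2ds&\le C\ep^{2\sigma}\log^2(1/\ep),\label{low1}\\
\EE\int_t^{t+1}\Lambda_\ep(\mu(s))^2ds&\le C\ep^2\log^2(1/\ep),\qquad \EE\int_t^{t+1}\Lambda(\mu(s))^2ds\le C.\label{low2}
\end{align}
\end{prop}

The powers of $\ep$ are those of the condensed equilibrium \eqref{BE}.

\begin{proof}
Fix $h\le y\le1/2$ and put $\ell=\log(1/y)$ and $X_y=\mu([y,2y))$. We apply Proposition \ref{lyap} with
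\[
\theta=e^{-h/R},\qquad R=\frac y{B\ell},
\]
where $B$ is a large constant. Then $mY=\sum_je^{-x_j/R}(\mu_j+h\gamma_j)$ satisfies
\begin{equation}\label{Ybound}
\kappa R^{\sigma+1}\le mY\le C .
\end{equation}
The levels with $x_j>y/2$ contribute at most $Ce^{-y/(4R)}=Cy^{B/4}$ to $mY$. We fix $B$ so large that this is at most $\kappa R^{\sigma+1}/2$ for all $y\le1/2$. The levels with $x_a\le y/2$ then carry at least half of the weight in \eqref{Llog}.

For such $a$ we bound $\lambda_a$ from below. Divide $[y,2y)$ into at most $C\ell$ intervals $I$ of length at most $R$, and keep only the pairs $b,c$ whose energies lie in the same interval. For these pairs,
\[
\theta^{|b-c|}\big(1-\theta^{\min\{b,c\}-a}\big)^2\ge\kappa,\qquad h^2f_{bc}\ge\kappa y^{-2\sigma}\mu_b(\mu_c-m\delta_{bc}).
\]
By the Cauchy--Schwarz and Young inequalities, and since $m\le Cy^\sigma$,
\[
\lambda_a\ge\kappa y^{-2\sigma}\Big(\sum_I\mu(I)^2-mX_y\Big)\ge\kappa\,\frac{X_y^2}{y^{2\sigma}\ell}-C\ell .
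\]
Therefore $L\log Y\ge\kappa X_y^2/(y^{2\sigma}\ell)-C\ell-C\Lambda$.

Let $\|\cdot\|_2$ be the norm of $L^2(\PP\otimes ds)$ on $[t,t+1]$. By \eqref{Ybound} the oscillation of $\log Y$ is at most $C\ell$. Dynkin's formula gives
\[
\|X_y\|_2\le Cy^\sigma\log(1/y)\,(1+\|\Lambda\|_2)^{1/2}.
\]
We sum over $y=h,2h,4h,\dots$ with $y<\ep$, with weights $1$ and $y^{1-\sigma}$, and obtain
\[
\ep^{-\sigma}\|\mu((0,\ep))\|_2+\ep^{-1}\|\Lambda_\ep\|_2\le C\log(1/\ep)\,(1+\|\Lambda\|_2)^{1/2}.
\]
With $\ep=1/2$ and \eqref{Lam}, this yields $\|\Lambda\|_2\le C(1+\|\Lambda\|_2)^{1/2}$. Since $\Omega_h$ is finite, $\|\Lambda\|_2<\infty$. Hence $\|\Lambda\|_2\le C$, and all three bounds follow.
\end{proof}

In particular the remainder in Lemma \ref{consist} satisfies
\begin{equation}\label{Rsmall}
\lim_{\ep\to0}\ \sup_{h,\,t}\ \EE\int_t^{t+1}\mathcal R_\ep(\mu(s))\,ds=0 .
\end{equation}

\section{Global in time estimates}

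\subsection{Moments}
The following inequality of Povzner type keeps the energy from escaping to infinity.

\begin{lem}\label{mom}
We have $LM_{1+\sigma}\le C(1+\Lambda)-\kappa M_2$. Hence, under assumption \textbf{2}, for all $T,R>0$,
\begin{equation}\label{mom2}
\EE\int_0^TM_2(\mu(t))\,dt\le C(1+T),\qquad \PP\Big(\sup_{t\le T}M_{1+\sigma}(\mu(t))>R\Big)\le\frac{C(1+T)}R .
\end{equation}
\end{lem}

\begin{proof}
Use \eqref{drift1} with $\vp=x^{1+\sigma}$. In the positive terms we may assume $b\le c$. Then $0\le\Delta_q\vp\le\vp_d-\vp_c\le Cx_bx_c^\sigma$, so that $hf_c\Delta_q\vp\le Cx_b\mu_c$. Since $h\gamma_a(f_a+f_d)\le\mu_a+\mu_d$, the positive cubic terms sum to at most $C\Lambda$. Since $h\sum_{a<b}\gamma_a\le x_b\gamma_b$, the positive quadratic term is at most $C\sum_{b\le c}x_b^2\mu_b\mu_c\le CM_1^2$.

Among the negative terms we keep only $-\sum_{a<d}\mu_a\,hf_d\,h\sum_{a<b<d}\Delta_q\vp$. The levels with $x_a\le X:=4E/\rho$ carry mass at least $\rho/2$. For these $a$ and for $x_d\ge2X$, strict convexity and homogeneity of $\vp$ give $h\sum_b\Delta_q\vp\ge\kappa x_d^{2+\sigma}$. So this term is at most $C-\kappa M_2$. The bounds \eqref{mom2} follow from Dynkin's formula, optional stopping and \eqref{low2}.
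\end{proof}

\subsection{Entropy}
Let $s(f)=(1+f)\log(1+f)-f\log f$, and put
\[
S(n)=m\log w(n)\ge0,\qquad \bar S=\int_0^\infty s(\bar f)\,x^\sigma dx .
\]

\begin{lem}\label{static}
We have $\limsup_{h\to0}m\log Z\le\bar S$. Moreover, for $\ep,\eta>0$ the set
\[
\mathcal A=\Big\{n\in\Omega_h:\ \sum_{\ep\le x_j\le1/\ep}|\mu_j-\bar\mu_j|>\eta\Big\}
\]
satisfies $\limsup_{h\to0}m\log w(\mathcal A)<\bar S$.
\end{lem}

\begin{proof}
Let $z_j=e^{-\alpha-\beta x_j}$. Let $\mathbf P$ be the law under which the $n_j$, $j\ge1$, are independent, with probabilities $\binom{n_j+g_j-1}{n_j}z_j^{n_j}(1-z_j)^{g_j}$ and means $g_j\bar f(x_j)$. Since $g_0=1$ and $\alpha\ge0$, every $n\in\Omega_h$ satisfies
\[
w(n)\le\bar Z\,\mathbf P\big((n_j)_{j\ge1}\big),\qquad \bar Z=e^{\alpha N+\beta hK}\prod_{j\ge1}(1-z_j)^{-g_j}.
\]
The other occupation numbers determine $n_0$, so $Z\le\bar Z$. Using $\alpha\rho_0=0$,
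\[
m\log\bar Z\to\alpha\rho+\beta E-\int\log(1-e^{-\alpha-\beta x})\,x^\sigma dx=\bar S .
\]
For $x_j\in[\ep,1/\ep]$ and small $|u|$, the $\mathbf P$-mean of $e^{u(n_j-g_j\bar f(x_j))}$ is at most $e^{Cu^2g_j}$. Chernoff's bound, summed over the $2^{C/h}$ choices of signs of $\mu_j-\bar\mu_j$, gives
\[
w(\mathcal A)\le\bar Z\,2^{C/h}\,e^{-(u\eta-Cu^2)/m}.
\]
Take $u>0$ small and note that $m/h\to0$.
\end{proof}

\subsection{Entropy production}
Let $\mathcal Q_\ep$ be the set of collisions whose four energies lie in $[\ep,1/\ep]$, and define
\[
D_\ep(n)=m\sum_{q\in\mathcal Q_\ep}\Big(\sqrt{r_q^+(n)}-\sqrt{r_q^-(n)}\Big)^2 .
\]

\begin{lem}\label{diss}
For every initial law and $T>0$, $\ \EE\int_0^TD_\ep(n(t))\,dt\le C+C_\ep h^{\sigma/2}\,T$.
\end{lem}

\begin{proof}
For $n,q$ with $r_q^+(n)>0$ put $J=\nu_t(n)r_q^+(n)$ and $J'=\nu_t(n+v_q)r_q^-(n+v_q)$. By reversibility,
\[
-\frac d{dt}H(\nu_t|\pi)=\sum_{n,q}(J-J')\log\frac J{J'}\ge4\mathcal D_t,\qquad \mathcal D_t:=\sum_{n,q}(\sqrt J-\sqrt{J'})^2 .
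\]
Since $H(\nu_0|\pi)\le\log Z$, Lemma \ref{static} gives $m\int_0^\infty\mathcal D_t\,dt\le C$. Restrict the sum to $\mathcal Q_\ep$ and use $2\sqrt{\nu_t(n)\nu_t(n')}\le\nu_t(n)+\nu_t(n')$. With $n=n(t)$, this gives
\begin{equation}\label{DV}
\mathcal D_t\ge\EE\sum_{q\in\mathcal Q_\ep}\sum_\pm\Big[r_q^\pm(n)-\sqrt{r_q^\pm(n)\,r_q^\mp(n\pm v_q)}\Big],
\end{equation}
where terms with $r_q^\pm(n)=0$ are zero. If $r_q^\mp(n\pm v_q)$ is replaced by $r_q^\mp(n)$, the sum becomes $D_\ep/m$. We bound the cost of this replacement.

Suppose the jump moves two particles from levels $i,j$ to levels $k,l$. Put $p=1+f_k+f_l$ and $\eta=2/g_a\le C_\ep h^\sigma\le1$. The jump decreases $P_{ij}$ and increases $f_{kl}$ by at most $\eta p$. So the square root in \eqref{DV} exceeds $\sqrt{r_q^+(n)r_q^-(n)}$ by at most
\[
h^2g_a\sqrt{f_{ij}P_{ij}}\,\sqrt{p+f_{kl}}\,\frac{\eta p}{\sqrt{f_{kl}+\eta p}}
\le h^2g_a\sqrt\eta\,(1+f_i)(1+f_j)(1+f_k+f_l).
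\]
Any three of the levels determine the fourth, $mh^2g_a\le C_\ep h^3$, and $h\sum_{\ep\le x_j\le1/\ep}(1+f_j)\le C_\ep$. The total cost, multiplied by $m$, is thus at most $C_\ep h^{\sigma/2}$.
\end{proof}

\section{Convergence}

\subsection{The kinetic limit}
We prove parts (a) and (b) of Theorem \ref{T2}. Fix $\vp\in C_b^2$ and $T>0$. By \eqref{noise}, \eqref{low2} and Doob's inequality, the martingale part of $\la\vp,\mu(t)\ra$ tends to zero in $L^2$, uniformly on $[0,T]$. By \eqref{rem} and \eqref{Rsmall},
\begin{equation}\label{approx}
\lim_{\ep\to0}\limsup_{h\to0}\EE\sup_{t\le T}\Big|\la\vp,\mu(t)-\mu(0)\ra-\int_0^tQ_\ep(\vp,\mu(s))\,ds\Big|=0 .
\end{equation}
Each $Q_\ep$ is bounded, so the processes $\la\vp,\mu(\cdot)\ra$ are tight, with continuous limits. Since $\mathcal M$ is compact, the same holds for $\mu(\cdot)$.

Let $F$ be a limit. By lower semicontinuity it inherits \eqref{low2} and \eqref{mom2}, and hence \eqref{Rsmall}. The second bound in \eqref{mom2} for $\mu$ also shows that $F_t$ has energy $E$ for all $t$. Since $Q_\ep$ is continuous, \eqref{approx} holds with $F$ in place of $\mu$. Letting $\ep\to0$ and using \eqref{rem}, we obtain the weak equation almost surely for each $\vp$. It then holds simultaneously for a countable dense subset of $C_c^2([0,\infty))$, and for all $\vp\in C_b^2$ by \eqref{KJ} and dominated convergence. This proves (a).

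For (b), let $\psi_\ep(x)=(1-x/\ep)_+$. For fixed $\ep$, $\la\psi_\ep,\mu(\cdot)\ra$ converges in law to $\la\psi_\ep,F_\cdot\ra$, jointly with $\mu$. As $\ep\to0$, $\la\psi_\ep,F_t\ra$ decreases to $F_t(\{0\})$. Finally
\[
0\le\la\psi_\ep,\mu\ra-mn_0\le\mu((0,\ep)),
\]
and by \eqref{low1} the right side tends to zero in $L^2(\PP\otimes dt)$ on $[0,T]$, uniformly in $h$. This proves (b).

\subsection{States with vanishing entropy production}

\begin{lem}\label{rigid}
Let $h\to0$ along a sequence, and let $n\in\Omega_h$ be configurations such that $\mu\to F$, $M_2(\mu)$ is bounded, and $D_\ep(n)\to0$ for every $\ep$. Then $F$ has mass $\rho$ and energy $E$, and
\begin{equation}\label{two}
F=x^\sigma f(x)\,dx+\rho'\delta_0,\qquad f(x)=\frac1{e^{\alpha'+\beta'x}-1},
\end{equation}
for some $\alpha',\rho'\ge0$ and $\beta'>0$. Moreover $\liminf S(n)\ge\int s(f)\,x^\sigma dx$.
\end{lem}

\begin{proof}
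The bound on $M_2$ gives the mass and energy of $F$. We may pass to subsequences, since $F$ determines $f$. For an interval $I$ we write $j\in I$ when $x_j\in I$.

\emph{Step 1: compactness.} Let $u_j=\sqrt{f_j/(1+f_j)}\in[0,1)$. For $b\ne c$,
\begin{equation}\label{uform}
m\Big(\sqrt{r_q^+}-\sqrt{r_q^-}\Big)^2=h^3\gamma_a\,(u_bu_c-u_au_d)^2\prod_{j=a,b,c,d}(1+f_j).
\end{equation}
Only $O(h^{-2})$ collisions in $\mathcal Q_\ep$ have $b=c$. Hence
\begin{equation}\label{cauchy}
h^3\sum_{i+j=k+l}|u_iu_j-u_ku_l|\to0,
\end{equation}
when the four energies are restricted to any compact subset of $(0,\infty)$.

Let $u$ be a weak-$*$ limit in $L^\infty$ of the step functions $u_{\lfloor x/h\rfloor}$. We claim that $u$ has a continuous version and that
\begin{equation}\label{strong}
h\sum_{j\in X}|u_j-u(x_j)|\to0\qquad\text{for every compact interval }X\subset(0,\infty).
\end{equation}
This is clear if $u=0$. Otherwise choose compact intervals $I\subset(0,\infty)$ with $\int_Iu>0$, and $I'\subset(0,\min I)$ with $|I'|>0$. Summing over $j\in I$ and $k\in I'$ in \eqref{cauchy} gives $h\sum_{i\in X}|A_hu_i-G_i|\to0$, where
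\[
A_h\to|I'|\int_Iu>0,\qquad G_i=h^2\sum_{k\in I'}u_k\sum_{j\in I}u_{i+j-k}.
\]
The $G_i$ are bounded, and $|G_{i+1}-G_i|\le Ch$ because the difference of the inner sums telescopes. The Arzel\`a--Ascoli theorem proves the claim.

Below we fix $X=[\ep,1/\ep]$ and call a level $j$ \emph{good} if $|u_j-u(x_j)|\le\eta'$, for a small $\eta'>0$ to be chosen. By \eqref{strong}, only $o(1/h)$ levels in $[\ep/4,4/\ep]$ are not good.

\emph{Step 2: $u$ is not identically zero.} Suppose it is, and fix $\eta>0$. Take $b,c\in X$, possibly equal, with $f_b,f_c\ge\eta$. For small $h$ we have $f_{bc}\ge f_bf_c/4$ and $P_{bc}\le(1+1/\eta)^2f_bf_c$. Uniformly in $b,c$, there are at least $\ep/(8h)$ levels $a\in[\ep/4,\ep/2]$ such that $a$ and $d$ are good. For these, $r_q^-\le r_q^+/4$ if $\eta'$ is small enough. Therefore
\[
D_{\ep/4}\ge\kappa_\ep\Big(h\sum_{b\in X,\ f_b\ge\eta}f_b\Big)^2 ,
\]
and so $\limsup\mu(X)\le C_\ep\eta$. As $\eta$ and $\ep$ are arbitrary, $F=\rho\delta_0$. This contradicts $E>0$.

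\emph{Step 3: identification of $u$.} By \eqref{cauchy} and \eqref{strong}, $u(x)u(x_*)=u(y)u(z)$ for all positive energies with $x+x_*=y+z$. In particular $u(y)u(z)=u(\frac{y+z}2)^2$. If $u(y)=0$, then $u$ vanishes on $(y/2,\infty)$, and by iteration everywhere. So $u>0$ and $\log u$ is affine, say $u^2=e^{-\alpha'-\beta'x}$. Since $u\le1$, we have $\alpha',\beta'\ge0$. By Fatou's lemma $f=u^2/(1-u^2)$ satisfies $\int x^\sigma f\,dx\le\rho$, so $\beta'>0$.

\emph{Step 4: no singular mass at positive energies.} Let $R>\sup_Xf$ be large, and take $b\in X$ with $f_b\ge R$. Uniformly in $b$, there are at least $\kappa_\ep h^{-2}$ pairs $a\in[\ep/4,\ep/2]$, $c\in[\ep,2\ep]$, $c\ne b$, such that $a,c,d$ are good. Since $u(x_a)u(x_d)=u(x_b)u(x_c)$ and $\sup_Xu<1$, these pairs satisfy
\[
u_bu_c-u_au_d\ge u(x_c)\big(u_b-u(x_b)\big)-3\eta'\ge\kappa'>0,
\]
if $R$ is large and $\eta'$ is small. By \eqref{uform}, $h\sum_{b\in X,\,f_b\ge R}f_b\le C'D_{\ep/4}\to0$, where $\kappa',C'$ do not depend on $h$. On the other levels of $X$ we use \eqref{strong} and bounded convergence. Thus $h\sum_{j\in X}|f_j-f(x_j)|\to0$, which proves \eqref{two}.

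Finally, $S(n)=h\sum_j\gamma_j\,g_j^{-1}\log\binom{n_j+g_j-1}{n_j}$ is a sum of nonnegative terms. By Stirling's formula, $g_j^{-1}\log\binom{n_j+g_j-1}{n_j}-s(f_j)\to0$ uniformly for $j\in X$ with $f_j\le R$. Fatou's lemma gives the lower bound on $S$.
\end{proof}

Lemma \ref{rigid} allows a condensate to coexist with an unsaturated cloud, that is, $\alpha'\rho'>0$. The next lemma shows that such a condensate evaporates.

\begin{lem}\label{sign}
If $F$ has the form \eqref{two} and $\vp(x)=e^{-x}$, then $Q(\vp,F)\le0$, with equality only if $\alpha'\rho'=0$.
\end{lem}

\begin{proof}
Since $\Lambda(F)<\infty$, the integrals converge absolutely. In the terms without $\delta_0$, symmetrize under $(y,z)\leftrightarrow(x,x_*)$. This produces the bracket in \eqref{UU}, which vanishes for $f$. The terms with two or more factors $\delta_0$ vanish because $W=0$. The remaining terms come from $\mathcal K_\vp(0,y,z)$, $2\mathcal K_\vp(x,0,z)$ and $2\mathcal J_\vp(0,z)$, and add up to
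\[
\rho'\iint(1-e^{-y})(1-e^{-z})\big[f(y)f(z)-f(y+z)\big(1+f(y)+f(z)\big)\big]\,dy\,dz .
\]
The bracket equals $(1-e^{\alpha'})f(y)f(z)(1+f(y+z))$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We work under assumption \textbf{2}, which is removed for $\sigma<1$ in Section \ref{init}. Take any sequence with $h\to0$ and $t\to\infty$. Let $n^*$ be the configuration at an independent time uniformly distributed in $[0,t]$, and let $\mu^*$ be its empirical measure.

\emph{Step 1: the entropy reaches its maximum.} By Lemmas \ref{mom} and \ref{diss}, $\EE M_2(\mu^*)\le C$ and $\EE D_\ep(n^*)\to0$ for every $\ep$. Apply Skorokhod's representation theorem, along a subsequence, to $\mu^*$, $M_2(\mu^*)$ and $(D_{1/k}(n^*))_{k\ge2}$ together. The hypotheses of Lemma \ref{rigid} then hold almost surely. So $\mu^*$ converges to a random measure $F$ of the form \eqref{two}, with mass $\rho$ and energy $E$.

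For $\vp=e^{-x}$, Dynkin's formula gives $|\EE L\la\vp,\mu^*\ra|\le C/t\to0$. By \eqref{Rsmall} and lower semicontinuity, $\EE\mathcal R_\ep(\mu^*)$ and $\EE\mathcal R_\ep(F)$ tend to zero with $\ep$, uniformly along the sequence. Lemma \ref{consist} therefore gives $\EE Q(\vp,F)=0$. By Lemma \ref{sign}, $\alpha'\rho'=0$ almost surely, which means $F=\bar F$. Hence $\liminf S(n^*)\ge\bar S$. Since $0\le S\le m\log Z\le\bar S+o(1)$, and the argument applies to every subsequence,
\begin{equation}\label{Smax}
\EE|S(n^*)-\bar S|\to0 .
\end{equation}
The function $s\mapsto H(\nu_s|\pi)$ is nonincreasing, and $mH(\nu_s|\pi)\le m\log Z-\EE S(n(s))$. Averaging over $s\in[0,t]$ and using \eqref{Smax} proves the second limit in \eqref{main}.

\emph{Step 2: the thermal cloud.} Let $\mathcal A$ be as in Lemma \ref{static}, so that $m\log w(\mathcal A)\le\bar S-2\kappa$ for small $h$. Since $w$ is invariant, the process started from $n$ lies in $\mathcal A$ at any given time with probability at most $w(\mathcal A)/w(n)$. By the Markov property and \eqref{Smax},
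\[
\PP(n(t)\in\mathcal A)\le\PP\big(S(n^*)<\bar S-\kappa\big)+e^{-\kappa/m}\to0 .
\]
Therefore, for every $\ep$,
\begin{equation}\label{cloud}
\EE\sum_{\ep\le x_j\le1/\ep}|\mu_j(t)-\bar\mu_j|\to0 .
\end{equation}
The total mass tends to $\rho$, and the mass above energy $R$ is at most $C/R$. It follows that
\begin{equation}\label{near0}
\EE\big|\mu(t)([0,\ep))-\bar F([0,\ep))\big|\to0\qquad\text{for every }\ep>0 .
\end{equation}

\emph{Step 3: the ground state.} By \eqref{near0}, $\EE(\mu_0(t)-\rho_0)_+\to0$. For the lower bound, fix $0<\tau\le1$. By \eqref{n0} and \eqref{low2},
\[
\EE\mu_0(t)\ge\EE\mu_0(s)-C\sqrt\tau\qquad\text{for }t-\tau\le s\le t .
\]
Average over $s$ and write $\mu_0=\mu([0,\ep))-\mu((0,\ep))$. Since the sequence of times was arbitrary, \eqref{near0} holds uniformly over $[t-\tau,t]$. Together with \eqref{low1}, this gives
\[
\liminf\EE\mu_0(t)\ge\rho_0-C\tau^{-1/2}\ep^\sigma\log(1/\ep)-C\sqrt\tau .
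\]
Let $\ep\to0$ and then $\tau\to0$. We conclude that $\EE|\mu_0(t)-\rho_0|\to0$.

By this, \eqref{cloud} and conservation of mass, the masses of $\mu(t)$ and $\bar\mu$ outside $\{0\}\cup[\ep,1/\ep]$ both converge to that of $\bar F$. The latter vanishes as $\ep\to0$. This proves the first limit in \eqref{main}.\qed

\subsection{End of the proof of Theorem \ref{T2}}
The total variation norm is weakly lower semicontinuous. So $\EE\|F_t-\bar F\|\le\limsup_{h\to0}\EE\|\mu(t)-\bar\mu\|$, and (c) follows from Theorem \ref{T1}. In (d), existence and uniqueness of the regular solution, and its coincidence with $F$, follow from (a) and Proposition \ref{uniq} in the Appendix. If $T_*=\infty$, we use this convergence on $[0,T]$. For $t\ge T$ we use
\[
\mathrm d(\mu(t),F_t)\le\|\mu(t)-\bar\mu\|+\mathrm d(\bar\mu,\bar F)+\|\bar F-F_t\| ,
\]
with Theorem \ref{T1} and (c), and then let $T\to\infty$.\qed

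\section{Initial data}\label{init}

We first show that for $\sigma<1$, and in particular for the box, Theorem \ref{T1} needs no assumption on the initial state. In this case $\Lambda\le C$, and $M_{1+\sigma}\le M_1^{1-\sigma}M_2^\sigma$ by H\"older's inequality. By Lemma \ref{mom} and Jensen's inequality, $y(t)=\EE M_{1+\sigma}(\mu(t))$ satisfies
\[
y'\le C-\kappa y^{1/\sigma}.
\]
Since $1/\sigma>1$, we get $y(1)\le C$ whatever $y(0)$ is. So assumption \textbf{2} holds at time one for every family of initial configurations, and \eqref{main} holds uniformly over them. This completes the proof of Theorem \ref{T1}.

For general $\sigma$, let $F_0$ have mass $\rho$, energy $E$ and $M_{1+\sigma}(F_0)<\infty$. Draw an infinite sequence of independent energies with law $F_0/\rho$, keep the first $\lfloor\rho/m\rfloor$, and round them down to multiples of $h$. By the strong law of large numbers, the hypotheses of both theorems hold for almost every sequence. One may also put all the particles on one excited level, which corresponds to $F_0=\rho\delta_{E/\rho}$. No initial condensate, no mass near zero and no lower bound on the entropy is required.

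Finally, consider the Schr\"odinger dynamics of Remark \ref{quantum}. Let $\psi_0$ be any normalized $N$-boson wave function with $H_0\psi_0=hK\psi_0$, subject to assumption \textbf{2} if $\sigma\ge1$. By Theorem \ref{T1}, $\EE\la\psi_t,n_0\psi_t\ra/N\to\rho_0/\rho$ as $N,t\to\infty$. For $E<E_c$, the averaged one-particle density matrix thus has an eigenvalue of order $N$ at all times beyond a fixed kinetic time.

\appendix
\section{Uniqueness of regular solutions}

For $\sigma=1/2$, results of the following kind are in \cite{Lu14}. We include a proof for completeness.

\begin{prop}\label{uniq}
Let $\sigma\le1$, and let $G$ be a global weak solution with $M_2(G_t)\in L^1_{loc}$ and $M_{-\sigma}(G_0)<\infty$. Then $G$ is regular on some interval $[0,\tau]$, $\tau>0$. It coincides with any regular solution with the same datum, on the whole interval of existence of the latter.
\end{prop}

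\begin{proof}
Let $\vp(x)=(x+\ep)^{-\sigma}$. For energies $a\le b\le c\le d=b+c-a$, the quantity $\Delta=\vp(a)+\vp(d)-\vp(b)-\vp(c)$ equals
\[
\frac1{\Gamma(\sigma)}\int_0^\infty s^{\sigma-1}e^{-s(a+\ep)}(1-e^{-s(b-a)})(1-e^{-s(c-a)})\,ds .
\]
Since $\sigma\le1$, it follows that
\[
0\le\Delta\le C\vp(a)\min\Big\{1,\frac b\ep,\frac{bc}{\ep^2}\Big\}\le C(bc)^\sigma\vp(a)\vp(b)\vp(c).
\]
Thus $\mathcal K_\vp(x,y,z)$ can be positive only when $\{y,z\}=\{b,c\}$. In that case it is at most $C\vp(x)\vp(y)\vp(z)$; for $x=d$ we use that $x^\sigma\vp(x)$ is increasing. Similarly $\mathcal J_\vp(b,c)\le Cb\,\vp(b)\vp(c)\le C(1+b)\vp(c)$. So $X(t)=\la\vp,G_t\ra$ satisfies $X'\le C(1+X)^3$, uniformly in $\ep$. Letting $\ep\to0$, we find that $M_{-\sigma}(G_t)$ stays bounded for a positive time after any time at which it is finite.

By a continuation argument, it remains to compare two regular solutions $F,G$ with the same datum on a compact time interval. Let $\omega(x)=1+x$. The kernel $W$ is bounded by each of $(xy)^{-\sigma}$, $(xz)^{-\sigma}$ and $(yz)^{-\sigma}$, and
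\[
k(y,z):=\frac12\int_0^{y+z}Wx^\sigma dx\le\max\{y,z\}^{1-\sigma}\le\omega(y)\omega(z).
\]
Hence $Q(\cdot,F_t)$ and $Q(\cdot,G_t)$ are signed measures whose $\omega$-weighted total variations are integrable in time. In particular $F$ and $G$ are continuous in total variation. All the measures involved therefore have densities with respect to one fixed finite measure.

Put $H_t=F_t-G_t$ and $\psi_t=\omega\,\mathrm{sign}(H_t)$. The chain rule for the densities gives, for almost every $t$,
\[
\frac d{dt}\la\omega,|H_t|\ra=Q(\psi_t,F_t)-Q(\psi_t,G_t).
\]
Expand the cubic difference into three terms, each linear in $H_t$. In each, bound $W$ by the two variables not integrated against $H_t$, and use $|\Delta\psi_t|\le2\omega(y)+2\omega(z)$. Since $M_{-\sigma}$ and $M_{1-\sigma}$ are bounded, these terms are at most $C\la\omega,|H_t|\ra$.

For the quadratic difference we use the classical cancellation of Di Blasio \cite{DB}. Since $\psi_tH_t=\omega|H_t|$ and $\omega(x)+\omega(x_*)-\omega(y)=\omega(z)$,
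\[
\iint\mathcal J_{\psi_t}\,H_t(dy)(F_t+G_t)(dz)\le2\iint k(y,z)\,\omega(z)\,|H_t|(dy)(F_t+G_t)(dz).
\]
The right side is at most $C(1+M_2(F_t+G_t))\la\omega,|H_t|\ra$. Gronwall's lemma gives $H_t=0$.
\end{proof}

\end{document}
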